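\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\sing}{\mathrm{s}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Soliton resolution for the cubic Schr\"odinger equation in $L^2$]{Soliton resolution for the focusing cubic Schr\"odinger equation in $L^2$, and its failure for Schwartz data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 37K40 (primary), 35B40, 30J15 (secondary)}
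\keywords{focusing cubic Schr\"odinger equation, soliton resolution, asymptotic velocity, singular inner function}

\begin{abstract}
We determine the large time distribution of mass for every $L^2$ solution of the focusing cubic Schr\"odinger equation on the line, with no decay, smallness or spectral assumption. The distribution of $x/t$ converges to a measure given by the canonical factorization of the reciprocal transmission coefficient $a$, and the Zakharov--Manakov formula for the amplitude of the radiation holds in measure. The solution resolves in $L^2$ into multisolitons and radiation, along sequences of times, if and only if $a$ has no singular inner factor. We then show that such factors occur for Schwartz data. In particular, there are Schwartz solutions without solitons which send an arbitrarily large fraction of their mass along a Cantor set of velocities.
\end{abstract}
\maketitle

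\section{Introduction}

\subsection{Physical context and motivation}
The focusing cubic Schr\"odinger equation governs the envelope of a nearly monochromatic wave in a weakly nonlinear medium, for instance a light pulse in a fibre or a wave group on deep water. It is completely integrable \cite{ZS}, and it is one of the models from which the \emph{soliton resolution conjecture} originates: a wave should eventually separate into coherent structures, each moving with its own velocity, and radiation which spreads like a linear wave. We refer to \cite{Tao} for an overview. Even for this model, the picture has been justified only for data with spatial decay and with restrictions on the spectrum. The purpose of this paper is to decide for which waves of finite mass it is correct.

\subsection{The focusing cubic Schr\"odinger equation}
We consider the Cauchy problem
\begin{equation}\label{nls}
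i\partial_tu+\partial_x^2u+2|u|^2u=0,\qquad u|_{t=0}=u_0\in L^2(\R).
\end{equation}
It is globally well-posed and conserves the mass $M=\|u_0\|_{L^2}^2$ \cite{Tsu}. To a potential $q\in L^2(\R)$ one attaches the \textbf{Zakharov--Shabat system}
\begin{equation}\label{zs}
\partial_x\phi=(-iz\sigma_3+Q)\phi,\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},
\end{equation}
and its reciprocal transmission coefficient $a(z;q)$, see Subsection \ref{sjost}. This function is analytic and bounded by $1$ in the upper half-plane $\C_+$. Its zeros $\lambda_j$, repeated according to multiplicity, are the \textbf{eigenvalues} of $q$. Its canonical factorization takes the form
\begin{equation}\label{fact}
\log\frac1{|a(z;q)|}=\sum_j\log\Big|\frac{z-\bar\lambda_j}{z-\lambda_j}\Big|+\frac12\int_\R\frac{\Im z}{|z-s|^2}\,d\nu_q(s)
\end{equation}
with a finite positive measure $\nu_q$, and one has the trace formula (cf.\ \cite{KT1})
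\begin{equation}\label{trace}
\|q\|_{L^2}^2=4\sum_j\Im\lambda_j+\nu_q(\R).
\end{equation}
For $q=u_0$ we write simply $a$ and $\nu$. Then $d\nu=\frac2\pi\log\frac1{|a(s)|}\,ds+d\nu_\sing$, where $\nu_\sing$ is singular with respect to Lebesgue measure. The measure $\nu_\sing$ describes the \textbf{singular inner factor} of $a$.

Zakharov--Manakov \cite{ZM} found the large time form of the radiation. Its \cite{Its} related it to parabolic cylinder functions, and rigorous proofs are based on the steepest descent method of Deift--Zhou, see \cite{DZ}. Borghese--Jenkins--McLaughlin \cite{BJM} proved soliton resolution for \eqref{nls} in space-time cones, with an error $O(t^{-3/4})$. They assume that $u_0\in H^1$, $xu_0\in L^2$, and that $a$ has finitely many zeros, all simple and none real. The spectral assumption is generic, but it can fail for Schwartz data \cite{Zhou}. Kamvissis treated certain data with infinitely many eigenvalues \cite{Kam1} or with real zeros \cite{Kam2}. In $L^2$ itself, orbital stability is known for solitons by Mizumachi--Pelinovsky \cite{MP} and for multisolitons by Koch--Tataru \cite{KT2}. For the resolution problem in $L^2$ for the Calogero--Moser derivative equation, see \cite{TZ}.

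It is therefore natural to ask where the mass of an \emph{arbitrary} solution of \eqref{nls} goes. We put
\[
\rho_t(y)=t\,|u(t,ty)|^2,
\]
which is the density of the velocity $y=x/t$. We define a measure $\mu$ of total mass $M$ by
\begin{equation}\label{mu}
\int\varphi\,d\mu=4\sum_j(\Im\lambda_j)\,\varphi(-4\Re\lambda_j)+\int\varphi(-4s)\,d\nu(s).
\end{equation}

\begin{theorem}[Asymptotic velocity in $L^2$]\label{vel}
Let $u_0\in L^2(\R)$. Then $\rho_t\,dy\rightharpoonup\mu$ as $t\to\infty$, that is,
\[
\lim_{t\to\infty}\int\varphi(x/t)\,|u(t,x)|^2\,dx=\int\varphi\,d\mu
\]
for every bounded continuous function $\varphi$.
\end{theorem}

The Lebesgue decomposition of this measure is $\mu=w\,dy+\mu_\sing$, where
\begin{equation}\label{w}
w(y)=\frac1{2\pi}\log\frac1{|a(-y/4)|},\qquad \mu_\sing(\R)=4\sum_j\Im\lambda_j+\nu_\sing(\R).
\end{equation}
On the absolutely continuous part the convergence is strong. This extends the amplitude formula of \cite{ZM} to all data of finite mass.

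\begin{theorem}[Amplitude of the radiation]\label{amp}
Let $u_0\in L^2(\R)$. As $t\to\infty$, we have $\sqrt{\rho_t}\to\sqrt w$ in measure and
\[
\big(\sqrt{\rho_t}-\sqrt w\big)^2\,dy\rightharpoonup\mu_\sing .
\]
\end{theorem}

We next turn to soliton resolution. We call $q\in L^2(\R)$ a \textbf{multisoliton} if $\nu_q=0$, that is, if $a(\cdot\,;q)$ is a Blaschke product. Those with finitely many eigenvalues are the classical $N$-solitons, including breathers and multiple pole solitons, see \cite{KT2}. Infinitely many eigenvalues are allowed.

\begin{definition}\label{def}
The solution $u$ \emph{resolves} along a sequence $t_n\to\infty$ if there are an at most countable family of nonzero multisolitons $q^k$, points $x_n^k$ with $|x_n^k-x_n^l|\to\infty$ for $k\ne l$, and a function $0\le W\in L^2(\R)$ such that
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\Big\|\,\Big|u(t_n)-\sum_{k\le K}q^k(\cdot-x_n^k)\Big|-t_n^{-1/2}W(\cdot/t_n)\Big\|_{L^2}=0 .
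\]
\end{definition}

\begin{theorem}[Soliton resolution in $L^2$]\label{res}
Let $u_0\in L^2(\R)$.
\begin{enumerate}
\item If $\nu_\sing=0$, then every sequence $t_n\to\infty$ has a subsequence along which $u$ resolves, with $W=\sqrt w$. The eigenvalues of the $q^k$, taken together and with multiplicity, are exactly those of $u_0$. Moreover $x_n^k/t_n\to-4\Re\lambda$ for every eigenvalue $\lambda$ of $q^k$.
\item If $\nu_\sing\ne0$, then $u$ does not resolve along any sequence.
\end{enumerate}
\end{theorem}

\begin{remark}
In Definition \ref{def} the radiation has the form $t^{-1/2}W(x/t)e^{i\Theta(t,x)}$ with an arbitrary real phase. Thus part (2) excludes every phase correction. Part (1), on the other hand, does not identify $\Theta$, and it locates the multisolitons only up to $o(t)$. For the data treated in \cite{BJM}, the description given there is much finer.
\end{remark}

The second alternative does occur, and neither smoothness nor rapid decay rules it out.

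\begin{theorem}[Failure of soliton resolution for Schwartz data]\label{fail}
Let $\mu_0$ be a nonzero finite positive measure on $\R$ with compact support.
\begin{enumerate}
\item There is $u_0\in L^2(\R)\cap C_b^\infty(\R)$ without eigenvalues such that $\mu=\mu_0$.
\item Assume that $\dist(\cdot,\operatorname{supp}\mu_0)^{-\gamma}$ is locally integrable for some $\gamma>0$. Then for every $\varepsilon>0$ there is $u_0\in\mathcal S(\R)$ without eigenvalues such that $\mu_\sing=\mu_0$ and $\int w\,dy<\varepsilon$. The corresponding solution does not resolve along any sequence.
\end{enumerate}
\end{theorem}

Part (2) applies, with $\gamma=1/4$, to any positive multiple of the Cantor measure. In that case all but $\varepsilon$ of the mass travels with velocities in a null set, while no single velocity carries positive mass. So this mass is neither radiation nor a countable collection of clusters with definite velocities, whatever their shape. The three factors of $a$ are compared in Table \ref{table}.

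\begin{table}[ht]
\caption{Summary of the results}\label{table}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
Factor of $a$&Mass&Velocities&Carried by\\ \hline
Blaschke&$4\sum_j\Im\lambda_j$&pure point&multisolitons\\ \hline
outer&$\int w\,dy$&absolutely continuous&radiation\\ \hline
singular inner&$\nu_\sing(\R)$&pure point or singular continuous&neither\\ \hline
\end{tabular}
\end{table}

\subsection{Some comments on the method}
\begin{enumerate}
\item For the linear equation, Theorems \ref{vel} and \ref{amp} follow by factorizing $e^{it\partial_x^2}$ into two chirps, a dilation and the Fourier transform. Our substitute is the factorization formula \eqref{key} for the propagator of the Lax pair. It separates the free phase $e^{\pm i(xz+2tz^2)}$ from factors which are bounded for all times. Its left side is $a$ times an entire function. The maximum principle then shows which part of $a$ lies on each side of a point $x$. No contour is deformed and no Riemann--Hilbert problem is solved, which is why the zeros of $a$ need not be controlled.

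\item For Theorem \ref{amp} we rescale at a point where the initial Jost functions have nontangential limits. A rescaling of this kind is used by Eichinger--Luki\'c--Simanek \cite{ELS} to prove universality. The limit is the parabolic cylinder system of \cite{Its}, which we obtain from Liouville's theorem.

\item The closest precursors of Theorem \ref{fail} are the solitons and rogue waves of infinite order of Bilman--Buckingham \cite{BB} and Bilman--Ling--Miller \cite{BLM}. They belong to $L^2$ and decay in time more slowly than linear waves \cite{BM}. In the present terms they correspond to a single atom of $\nu_\sing$, and they decay slowly in space. We are not aware of an earlier example with singular continuous velocities.

\item Our data are limits of $N$-solitons, in the spirit of Marchenko \cite{Mar}. To reach the Schwartz class we multiply a singular inner function by an outer function vanishing to infinite order. This is a classical device in function theory, see \cite{TW}.
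\end{enumerate}

Section \ref{prelim} collects the facts on Jost functions and proves the factorization formula. Theorems \ref{vel}, \ref{amp} and \ref{res} are proved in Subsections \ref{pvel}, \ref{pamp} and \ref{pres}. Section \ref{pfail} is devoted to Theorem \ref{fail}.

\section{Preliminaries and key ingredients}\label{prelim}

\noindent\textbf{Notation and known results.} We write $z=\xi+i\eta$. Vectors in $\C^2$ carry the Euclidean norm and matrices the operator norm. The standard basis is $e_1,e_2$, and $v^*=(\bar v_2,-\bar v_1)$ for $v\in\C^2$. Note that $(Av)^*=Av^*$ for $A\in SU(2)$. The Fourier transform is unitary, and $C_b^\infty$ is the space of smooth functions with all derivatives bounded.

The solution of \eqref{nls} depends continuously on $u_0\in L^2$, locally uniformly in time \cite{Tsu}. The inverse scattering theory of Schwartz solutions can be found in \cite[Part One]{FT}. For boundary values and factorization of bounded analytic functions we refer to \cite[Chapter II]{Gar}.

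\begin{lemma}\label{schur}
Let $h$ be analytic in $\C_+$, with $|h|\le1$ and $\liminf_{\kappa\to\infty}\kappa\log(1/|h(i\kappa)|)<\infty$. Then $h$ has a representation \eqref{fact} in terms of its zeros $\lambda_j$ and a finite positive measure $\nu[h]$, and
\[
m(h):=\lim_{\kappa\to\infty}2\kappa\log\frac1{|h(i\kappa)|}=4\sum_j\Im\lambda_j+\nu[h](\R).
\]
Moreover, the measures $\frac2\pi\log\frac1{|h(\xi+i\eta)|}\,d\xi$ have mass at most $m(h)$ and converge weakly to $\nu[h]$ as $\eta\to0$.
\end{lemma}

\begin{proof}
The canonical factorization gives \eqref{fact} with a possibly infinite measure and an extra term $c\eta$, $c\ge0$. The hypothesis forces $c=0$. At $z=i\kappa$ the $j$-th term of the sum equals $\frac12\log(1+4\kappa\Im\lambda_j/|i\kappa-\lambda_j|^2)$. Hence Fatou's lemma shows that $4\sum\Im\lambda_j+\nu[h](\R)$ is finite, and dominated convergence gives the limit. The last assertion follows from the properties of the Poisson kernel and from
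\[
\int_\R\log\Big|\frac{\xi+i\eta-\bar\lambda}{\xi+i\eta-\lambda}\Big|\,d\xi=2\pi\min(\eta,\Im\lambda).\qedhere
\]
\end{proof}

Let $\E$ be the group of entire $2\times2$ matrix functions with values in $SU(2)$ on $\R$.

\begin{lemma}\label{normal}
An element of $\E$ which is bounded in $\C_+$ is constant. If $\Phi_n\in\E$ and $\int_{D\cap\C_+}\log\|\Phi_n\|\,d\xi d\eta$ is bounded for every disc $D$, then a subsequence converges locally uniformly to an element of $\E$.
\end{lemma}

\begin{proof}
For $\Phi\in\E$, analytic continuation gives $\det\Phi=1$ and shows that $\Phi(\bar z)^{-1}$ is the adjoint of $\Phi(z)$. Hence $\|\Phi(\bar z)\|=\|\Phi(z)\|\ge1$. The first claim is now Liouville's theorem. The second follows from the subharmonicity of $\log\|\Phi_n\|$ and Montel's theorem.
\end{proof}

\subsection{Jost functions}\label{sjost}
The material of this subsection is standard, cf.\ \cite{KT1,KVZ}. Let $q\in L^2(\R)$ and $z\in\C_+$. The \textbf{Jost functions} $f(x;z)$ and $g(x;z)$ are defined by requiring that $e^{-izx}f$ and $e^{izx}g$ solve \eqref{zs}, with $f\to e_1$ as $x\to-\infty$ and $g\to e_2$ as $x\to+\infty$. Thus
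\begin{equation}\label{jost}
f_1'=qf_2,\quad f_2'=2izf_2-\bar qf_1,\qquad g_1'=-2izg_1+qg_2,\quad g_2'=-\bar qg_1 .
\end{equation}
In integral form,
\begin{equation}\label{volt}
f_2(x)=-\int_{-\infty}^xe^{2iz(x-r)}\bar q(r)f_1(r)\,dr,\qquad f_1(x)=1+\int_{-\infty}^xq(s)f_2(s)\,ds,
\end{equation}
and similarly for $g$. Since $\iint_{r<s}e^{-2\eta(s-r)}|q(s)q(r)|\,drds\le\|q\|_{L^2}^2/2\eta$, the Volterra series converge. The Jost functions are analytic in $z$. They are Lipschitz functions of $q$ on bounded subsets of $L^2$, uniformly for $x\in\R$ and $\eta\ge\eta_0>0$. Translating $q$ translates $f$ and $g$. We set
\[
a(z;q)=\det(f,g)=\lim_{x\to+\infty}f_1(x;z)=\lim_{x\to-\infty}g_2(x;z).
\]
In particular $f_1(x;z)=a(z;q1_{(-\infty,x)})$ and $g_2(x;z)=a(z;q1_{(x,\infty)})$.

\begin{lemma}\label{basic}
Let $q\in L^2(\R)$ and $x\in\R$.
\begin{enumerate}
\item We have $|f|,|g|,|a|\le1$ in $\C_+$, and $|f(x;s)|=|g(x;s)|=1$ for almost every $s\in\R$.
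\item We have $|f_2|,|g_1|\le\|q\|_{L^2}/2\sqrt\eta$ and
\[
|1-f_1(x;z)|\le\frac1{2\eta}\int_{-\infty}^x|q|^2,\qquad |1-g_2(x;z)|\le\frac1{2\eta}\int_x^{\infty}|q|^2 .
\]
\item For $\kappa\ge\|q\|_{L^2}^2$,
\[
2\kappa\log\frac1{|a(i\kappa;q)|}=\int\frac{4\kappa^2}{4\kappa^2+k^2}|\widehat q(k)|^2\,dk+O\big(\kappa^{-1}\|q\|_{L^2}^4\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{jost}, $\partial_x|f|^2=-4\eta|f_2|^2$ and $\partial_x|g|^2=4\eta|g_1|^2$, which gives the bounds in (1). The transfer matrix of \eqref{zs} between two points belongs to $\E$. Hence $|g(x';s)|=|g(x;s)|$ for almost every $s$, and the Poisson formula gives
\[
|g(x';i)|\le\frac1\pi\int\frac{|g(x;s)|}{1+s^2}\,ds .
\]
The left side tends to $1$ as $x'\to\infty$, so $|g(x;s)|=1$ almost everywhere. The argument for $f$ is the same. Part (2) follows from \eqref{volt}, part (1) and Young's inequality. Inserting (2) into \eqref{volt}, we get
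\[
1-a(i\kappa;q)=\iint_{r<s}e^{-2\kappa(s-r)}q(s)\bar q(r)\,drds+O\big(\kappa^{-2}\|q\|_{L^2}^4\big).
\]
Taking real parts and using Plancherel's theorem, we obtain (3).
\end{proof}

Lemmas \ref{schur} and \ref{basic} prove \eqref{fact} and \eqref{trace}.

\subsection{Factorization formula for the Lax propagator}
Let $u$ solve \eqref{nls}. We denote the Jost functions of $u(t)$ by $f(t,x;z)$ and $g(t,x;z)$, and put
\[
f^0(z)=f(0,0;z),\qquad g^0(z)=g(0,0;z),\qquad\theta=xz+2tz^2 .
\]

\begin{lemma}\label{lax}
We have $a(\cdot\,;u(t))=a$ for all $t$. Moreover, there are $\Phi(t,x;\cdot)\in\E$, solving \eqref{zs} with $q=u(t)$, such that
\begin{equation}\label{evol}
f(t,x;z)=e^{i\theta}\Phi(t,x;z)f^0(z),\qquad g(t,x;z)=e^{-i\theta}\Phi(t,x;z)g^0(z).
\end{equation}
Consequently, for $z\in\C_+$ and $v\in\C^2$,
\begin{equation}\label{key}
a\,\Phi v=\det(v,g^0)\,e^{-i\theta}f+\det(f^0,v)\,e^{i\theta}g,\qquad\|\Phi\|\le\frac{2e^{|\Im\theta|}}{|a|}.
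\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{key} follows from \eqref{evol} by applying $\Phi$ to Cramer's rule $av=\det(v,g^0)f^0+\det(f^0,v)g^0$.

First let $u_0\in\mathcal S(\R)$. Then \eqref{zs}, with $q=u(t)$, is compatible with
\[
\partial_t\phi=\begin{pmatrix}-2iz^2+i|u|^2&2zu+iu_x\\-2z\bar u+i\bar u_x&2iz^2-i|u|^2\end{pmatrix}\phi,
\]
and $e^{-i\theta}f$, $e^{i\theta}g$ solve both systems \cite{ZS,FT}. Let $\Phi$ be the joint matrix solution with $\Phi(0,0;z)=I$. The coefficient matrices are traceless, polynomial in $z$, and skew-Hermitian for real $z$. So $\Phi\in\E$, \eqref{evol} holds, and $a$ is conserved.

In general, take Schwartz data converging to $u_0$ in $L^2$, with associated functions $a_n$ and $\Phi_n$. For each $(t,x)$ the Jost functions converge. By Lemma \ref{schur}, the integrals of $\log(1/|a_n|)$ over horizontal lines are uniformly bounded. By \eqref{key} and Lemma \ref{normal}, the sequence $\Phi_n(t,x;\cdot)$ is therefore precompact in $\E$. Its limit is determined by \eqref{evol}, since $a\not\equiv0$. The transfer matrices of \eqref{zs} converge as well, so the limit solves \eqref{zs}.
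\end{proof}

\section{Proofs of the main results}

\begin{remark}[Strategy of the proofs]
The mass to the left of $x$ is $m(f_1(t,x;\cdot))$. Put $z_0=-x/4t$. Then $\Im\theta=4t\eta(\xi-z_0)$, so $e^{2i\theta}$ is small in the quadrant $\xi>z_0$ when $t$ is large. In that quadrant \eqref{key} says that $f$ is asymptotically divisible by $a$. This bounds the mass on the left from below. In the same way $g$ bounds the mass on the right from below, and the two bounds add up to $M$. Theorem \ref{amp} comes from the same formula at distance $t^{-1/2}$ from $z_0$, and Theorem \ref{res} then follows by counting mass.
\end{remark}

\subsection{Asymptotic velocity in $L^2$}\label{pvel}

\begin{proposition}\label{div}
Let $t_n\to\infty$, $x_n/t_n\to y$ and $z_0=-y/4$. Assume that $f(t_n,x_n;\cdot)\to F$ and $g(t_n,x_n;\cdot)\to G$ locally uniformly in $\C_+$. For every compact set $K\subset\{z\in\C:\xi>z_0\}$ there is $C=C(K,z_0,M)$ such that
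\[
|F(z)|\le e^{C\eta}|a(z)|,\qquad z\in K\cap\C_+ .
\]
The same holds for $G$ and compact sets $K\subset\{z\in\C:\xi<z_0\}$.
\end{proposition}

\begin{proof}
An index $n$ means evaluation at $(t_n,x_n)$. Put
\[
\ell_n(z)=\log^+\|e^{i\theta_n}\Phi_n(z)\|\quad(\eta\ge0),\qquad\ell_n(z)=0\quad(\eta<0).
\]
Since $e^{i\theta_n}\Phi_n$ is entire and is unitary on $\R$, the function $\ell_n$ is continuous and subharmonic on $\C$. Let $K'\subset\{\xi>z_0\}$ be compact. For large $n$ we have $\Im\theta_n\ge0$ on $K'\cap\C_+$, and there \eqref{key} gives $\ell_n\le\log(2/|a|)$. By Lemma \ref{schur}, the integral of $\ell_n$ over $K'$ is bounded in terms of $K'$ and $M$. By the mean value inequality, $\ell_n\le C$ on a neighbourhood of $K$ for large $n$. As $\ell_n$ vanishes on $\R$, comparison with the harmonic measure of the arc of a half-disc improves this to $\ell_n\le C\eta$ on $K\cap\C_+$. The constants depend only on $K$, $z_0$ and $M$.

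Let $z\in K\cap\C_+$ and $|v|=1$. By \eqref{key},
\[
\big|\det(v,g^0)f(t_n,x_n)+\det(f^0,v)e^{2i\theta_n}g(t_n,x_n)\big|\le e^{C\eta}|a|.
\]
Here $e^{2i\theta_n}\to0$. Letting $n\to\infty$ and maximizing over $v$, we obtain $|g^0|\,|F|\le e^{C\eta}|a|$.

We apply this to the solution $u(t,\cdot+b)$ and the points $x_n-b$. This does not change $F$, $a$ or $C$, and it replaces $g^0(z)$ by $g(0,b;z)$. Since $|g(0,b;z)|\to1$ as $b\to+\infty$, the bound for $F$ follows. For $G$ we use $e^{-i\theta_n}\Phi_n$ instead and let $b\to-\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{vel}]
Fix $y\in\R$ and a sequence $t_n\to\infty$ along which $\int_{-\infty}^y\rho_{t_n}$ has a limit $m_-$. By Montel's theorem, we may assume that Proposition \ref{div} applies with $x_n=yt_n$. By Lemma \ref{basic}(2), $|1-F_1(i\kappa)|\le m_-/2\kappa$. So Lemma \ref{schur} applies to $F_1$, and $m(F_1)\le m_-$.

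By Proposition \ref{div}, every zero of $a$ with $\xi>z_0$ is a zero of $F_1$ of at least the same multiplicity. We also have $\log(1/|F_1|)\ge\log(1/|a|)-C\eta$ near each real point to the right of $z_0$. Letting $\eta\to0$, we find that $\nu[F_1]\ge\nu$ on $(z_0,\infty)$. Therefore
\[
m_-\ge m(F_1)\ge4\sum_{\Re\lambda_j>z_0}\Im\lambda_j+\nu((z_0,\infty))=\mu((-\infty,y)).
\]
The same argument with $G_2$ gives $M-m_-\ge\mu((y,\infty))$. Since $\mu(\R)=M$, we conclude that $\int_{-\infty}^y\rho_t\to\mu((-\infty,y))$ whenever $\mu(\{y\})=0$. All the measures have mass $M$, so this is the claimed weak convergence.
\end{proof}

\subsection{Amplitude of the radiation}\label{pamp}
We call $y$ \emph{regular} if $f^0$ and $g^0$ have nontangential limits $f_*$ and $g_*$ at $z_0=-y/4$, with $|f_*|=|g_*|=1$ and $a_*:=\det(f_*,g_*)\ne0$. By Lemma \ref{basic}(1), and since $a\not\equiv0$, almost every $y$ is regular. At such a point $w(y)=\frac1{2\pi}\log(1/|a_*|)$.

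\begin{lemma}\label{local}
Let $y$ be regular and $t_n\to\infty$. Assume that
\[
q_n(X)=\sqrt{t_n}\,e^{2iz_0\sqrt{t_n}X}\,u\big(t_n,yt_n+\sqrt{t_n}X\big)
\]
converges weakly to $q$ in $L^2(0,1)$. Then $|q|^2=w(y)$ almost everywhere on $(0,1)$.
\end{lemma}

\begin{proof}
$\bullet$ \textbf{Step I:} Rescaling. Put $x=yt_n+\sqrt{t_n}X$, $z=z_0+\zeta/\sqrt{t_n}$ and
\[
\Psi_n(X;\zeta)=e^{iz_0\sqrt{t_n}X\sigma_3}\,\Phi(t_n,x;z),\qquad\vartheta=X\zeta+2\zeta^2 .
\]
Then $\theta-\vartheta$ is real, $\Psi_n(X;\cdot)\in\E$, and $\Psi_n$ solves \eqref{zs} in $X$ with potential $q_n$ and spectral parameter $\zeta$.

Let $h_n(\zeta)=\log(1/|a(z)|)\ge0$. The Poisson inequality in the half-plane $\Im\zeta>\eta$ gives
\[
\int_{-L}^Lh_n(\xi+i\eta)\,d\xi\le5\pi L\,h_n(2iL),\qquad0<\eta<L,
\]
and $h_n(2iL)\to\log(1/|a_*|)$. By \eqref{key} and Lemma \ref{normal}, a subsequence of $\Psi_n(0;\cdot)$ converges to some $\Psi_0\in\E$. By the Arzel\`a--Ascoli theorem, transfer matrices on $[0,1]$ are continuous under weak convergence of the potential. Hence $\Psi_n(X;\zeta)\to\Psi(X;\zeta)$, where $\Psi$ solves \eqref{zs} with potential $q$ and $\Psi(0;\cdot)=\Psi_0$. Passing to the limit in \eqref{evol}, we get
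\begin{equation}\label{bounds}
|e^{i\vartheta}\Psi(X;\zeta)f_*|\le1,\qquad|e^{-i\vartheta}\Psi(X;\zeta)g_*|\le1,\qquad\zeta\in\C_+ .
\end{equation}

\noindent$\bullet$ \textbf{Step II:} The modulus of $q$ is constant. Fix $X$. Since $2(\zeta+X/4)^2-\vartheta$ is real, the function $\widetilde\Psi(\zeta)=\Psi_0(\zeta+X/4)$ also satisfies \eqref{bounds}. We have
\[
\Psi\widetilde\Psi^{-1}=\big(e^{i\vartheta}\Psi f_*,\,e^{-i\vartheta}\Psi g_*\big)\big(e^{i\vartheta}\widetilde\Psi f_*,\,e^{-i\vartheta}\widetilde\Psi g_*\big)^{-1}.
\]
Both matrices in parentheses are bounded in $\C_+$ and have determinant $a_*$. By Lemma \ref{normal},
\[
\Psi(X;\zeta)=C(X)\Psi_0(\zeta+X/4),\qquad C(X)\in SU(2).
\]
The function $C$ is absolutely continuous and $C(0)=I$. Let $A=\frac14\Psi_0'\Psi_0^{-1}$. Differentiating at a Lebesgue point $X$ of $q$, we obtain for all $\zeta$
\begin{equation}\label{compat}
-i\zeta\sigma_3+Q(X)=C'(X)C(X)^{-1}+C(X)A(\zeta+X/4)C(X)^{-1}.
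\end{equation}
Thus $A(\zeta)=\zeta A_1+A_0$ is affine, and $C(X)A_1C(X)^{-1}=-i\sigma_3$ for all $X$. It follows that $A_1=-i\sigma_3$ and that $C(X)$ is diagonal. Since $\Psi_0\in\E$,
\[
A_0=\begin{pmatrix}i\beta&c\\-\bar c&-i\beta\end{pmatrix},\qquad\beta\in\R,\ c\in\C .
\]
The off-diagonal part of \eqref{compat} now gives $|q|=|c|$ almost everywhere.

\smallskip
\noindent$\bullet$ \textbf{Step III:} The value of $|c|$. The entire functions $F=e^{2i\zeta^2}\Psi_0f_*$ and $G=e^{-2i\zeta^2}\Psi_0g_*$ have modulus at most $1$ in $\C_+$ and modulus $1$ on $\R$. They satisfy $\det(F,G)=a_*$ and
\begin{equation}\label{pc}
F_1'=4i\beta F_1+4cF_2,\qquad F_2'=(8i\zeta-4i\beta)F_2-4\bar cF_1 .
\end{equation}
By Cauchy's estimate, $F'(i\kappa)=O(1/\kappa)$. The second equation gives $F_2(i\kappa)\to0$, and hence
\begin{equation}\label{prod}
F_1(i\kappa)G_2(i\kappa)\to a_*\ne0\qquad(\kappa\to\infty).
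\end{equation}
The first equation then gives $\beta=0$.

Let $\Sigma=\{|\zeta|\ge1,\ \pi/2\le\arg\zeta\le\pi\}$ and $R=F_2-\bar cF_1/(2i\zeta)$. On $\Sigma$ the function $R$ is bounded, and \eqref{pc} gives $R'-8i\zeta R=O(|\zeta|^{-1})$. For $\zeta\in\Sigma$ the ray $\zeta_s=\zeta+se^{3\pi i/4}$, $s\ge0$, stays in $\Sigma$. On it $|\zeta_s|\ge|\zeta|$ and
\[
\big|e^{-4i(\zeta_s^2-\zeta^2)}\big|\le e^{-4\sqrt2\,|\zeta|s}.
\]
Integrating $(e^{-4i\zeta^2}R)'$ along this ray, we find $R=O(|\zeta|^{-2})$ on $\Sigma$. Therefore
\[
F_2=O(|\zeta|^{-1}),\qquad\big(\zeta^{2i|c|^2}F_1\big)'=4c\,\zeta^{2i|c|^2}R=O(|\zeta|^{-2})\qquad\text{on }\Sigma .
\]
The first bound shows that $|F_1(-\kappa)|\to1$. We integrate the second over the quarter circle from $-\kappa$ to $i\kappa$. Since $|\zeta^{2i|c|^2}|=e^{-2|c|^2\arg\zeta}$, we obtain $|F_1(i\kappa)|\to e^{-\pi|c|^2}$.

The function $\big(\overline{G_2(-\bar\zeta)},\overline{G_1(-\bar\zeta)}\big)$ also solves \eqref{pc} and has the same bounds as $F$. So $|G_2(i\kappa)|\to e^{-\pi|c|^2}$ as well. By \eqref{prod}, $|a_*|=e^{-2\pi|c|^2}$, that is, $|c|^2=w(y)$.
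\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{amp}]
Let $\varepsilon>0$. For every regular $y$,
\[
\liminf_{t\to\infty}\int_0^1\big(\sqrt{\rho_t}+\varepsilon\rho_t\big)\big(y+X/\sqrt t\big)\,dX\ge\sqrt{w(y)} .
\]
Indeed, along a sequence on which the integral is bounded, the functions $q_n$ of Lemma \ref{local} are bounded in $L^2(0,1)$, and the $L^1$ norm is weakly lower semicontinuous.

We multiply by $0\le\varphi\in L^2\cap L^\infty$, integrate in $y$ and use Fatou's lemma. Note that $\|\sqrt{\rho_t}\|_{L^2}^2=M$ and that translations are continuous in $L^2$. Letting $\varepsilon\to0$, we get
\[
\liminf_{t\to\infty}\int\varphi\sqrt{\rho_t}\,dy\ge\int\varphi\sqrt w\,dy .
\]
By density this holds for all $0\le\varphi\in L^2$. Let $\chi\ge0$ be bounded and continuous. Expanding the square, taking $\varphi=\chi\sqrt w$ and using Theorem \ref{vel}, we obtain
\begin{equation}\label{hell}
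\limsup_{t\to\infty}\int\chi\big(\sqrt{\rho_t}-\sqrt w\big)^2dy\le\int\chi\,d\mu-\int\chi w\,dy=\int\chi\,d\mu_\sing .
\end{equation}
Since $\mu_\sing$ is singular, we can make the right side arbitrarily small with $\chi=1$ outside a set of arbitrarily small Lebesgue measure. Hence $\sqrt{\rho_t}\to\sqrt w$ in measure, and therefore weakly in $L^2$. With this weak convergence, the same expansion turns \eqref{hell} into a limit with equality.
\end{proof}

\subsection{Soliton resolution in $L^2$}\label{pres}
Let $v_n$ be bounded in $L^2(\R)$. A \emph{profile decomposition} of $v_n$ consists of at most countably many nonzero $q^k\in L^2$ and points $x_n^k$, with $|x_n^k-x_n^l|\to\infty$ for $k\ne l$, such that
\begin{equation}\label{profile}
\lim_{K\to\infty}\limsup_{n\to\infty}\,\sup_x\|r_n^K\|_{L^2(x,x+1)}=0,\qquad r_n^K=v_n-\sum_{k\le K}q^k(\cdot-x_n^k).
\end{equation}
This implies that $v_n(\cdot+x_n^k)\to q^k$ in $L^2_{\rm loc}$ for each $k$.

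\begin{lemma}\label{count}
Assume that $v_n$ has a profile decomposition and that $a(\cdot\,;v_n)\to h$ locally uniformly in $\C_+$. Then the zeros of $h$ are exactly the eigenvalues of the $q^k$, taken together and with multiplicity.
\end{lemma}

\begin{proof}
Suppose that $p_1$ is supported to the left of $p_2$, with a gap of length $L$ between them. We evaluate $a=f_1g_2-f_2g_1$ in the gap. By \eqref{jost} and Lemma \ref{basic}(1),
\begin{equation}\label{gap}
|a(z;p_1+p_2)-a(z;p_1)a(z;p_2)|\le e^{-2\eta L}.
\end{equation}

Now let $q\in L^2$, and let $r_n$ be bounded in $L^2$ with $r_n\to0$ in $L^2_{\rm loc}$. Choose $L_n\to\infty$ such that $\|r_n\|_{L^2(-2L_n,2L_n)}\to0$. Up to $o(1)$ in $L^2$, we may replace $q$ by its restriction to $|x|<L_n$ and $r_n$ by its restriction to $|x|>2L_n$. By \eqref{gap} and the Lipschitz continuity of $a$, we get $a(z;q+r_n)-a(z;q)a(z;r_n)\to0$.

We apply this $K$ times, and pass to a subsequence along which $a(\cdot\,;r_n^K)\to h_K$. This gives
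\[
h=h_K\prod_{k\le K}a(\cdot\,;q^k),
\]
where $h_K\not\equiv0$ by Lemma \ref{basic}(2). It remains to show that a given point of $\C_+$ is not a zero of $h_K$ when $K$ is large.

Suppose that $\sup_x\|r\|_{L^2(x,x+1)}\le\delta$ and $a(z;r)=0$. Then $\phi=e^{-izx}f$ is a multiple of $e^{izx}g$, and so it is bounded. Solving \eqref{zs} for $\phi_1$ from $+\infty$ and for $\phi_2$ from $-\infty$, we get
\[
\|\phi_1\|_{L^\infty}\le\frac{\delta}{1-e^{-\eta}}\|\phi_2\|_{L^\infty},\qquad\|\phi_2\|_{L^\infty}\le\frac{\delta}{1-e^{-\eta}}\|\phi_1\|_{L^\infty}.
\]
Hence $1-e^{-\eta}\le\delta$. The claim follows from \eqref{profile} and Hurwitz's theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{res}]
$\bullet$ \textbf{Step I:} A mass identity. Let $t_n\to\infty$ and suppose that $v_n=u(t_n)$ has a profile decomposition. Put $R_n=t_n^{-1/2}\sqrt w(\cdot/t_n)$, so that $\sup_x\|R_n\|_{L^2(x,x+1)}\to0$. On the windows $|x-x_n^k|<L$, $k\le K$, both $r_n^K$ and $R_n$ tend to $0$ in $L^2$. Outside these windows, $v_n-r_n^K$ is small in $L^2$ when $L$ is large. Therefore
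\[
\big\||v_n|-R_n\big\|_{L^2}^2=\sum_{k\le K}\|q^k\|_{L^2}^2+\big\||r_n^K|-R_n\big\|_{L^2}^2+o(1).
\]
By Theorem \ref{amp} and \eqref{w}, the left side tends to $4\sum\Im\lambda_j+\nu_\sing(\R)$. By Lemma \ref{count} with $h=a$, and by \eqref{trace},
\[
\sum_k\|q^k\|_{L^2}^2=4\sum_j\Im\lambda_j+\sum_k\nu_{q^k}(\R).
\]
We conclude that
\begin{equation}\label{defect}
\nu_\sing(\R)=\sum_k\nu_{q^k}(\R)+\lim_{K\to\infty}\lim_{n\to\infty}\big\||r_n^K|-R_n\big\|_{L^2}^2 .
\end{equation}

\noindent$\bullet$ \textbf{Step II:} Proof of (1). By Lemma \ref{basic}(3) and the conservation of $a$ and $M$,
\[
\lim_{\kappa\to\infty}\sup_t\int\frac{k^2}{4\kappa^2+k^2}|\widehat u(t,k)|^2\,dk=0 .
\]
So the translates of the functions $u(t)$ form a precompact set in $L^2_{\rm loc}$. A subsequence of $u(t_n)$ therefore has a profile decomposition, by the usual extraction. At each stage one centres the remainder at a point where its local norm is at least half of the supremum, and subtracts the limit. Each subtraction lowers the limiting mass by $\|q^k\|_{L^2}^2$. Hence $\|q^k\|_{L^2}\to0$ if the process does not stop, and \eqref{profile} follows. If $\nu_\sing=0$, then \eqref{defect} shows that every $q^k$ is a multisoliton and that $u$ resolves with $W=\sqrt w$. The assertion on eigenvalues is Lemma \ref{count}.

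By Theorem \ref{vel}, $x_n^k/t_n$ is bounded for each $k$, and we may assume that it tends to some $y^k$. Let $\lambda$ be an eigenvalue of $u_0$, and let $y>-4\Re\lambda$ be different from all the $y^k$. The profiles with $y^k<y$ form a profile decomposition of $u(t_n)1_{(-\infty,yt_n)}$. Along a subsequence, the coefficients $a$ of these potentials converge to the function $F_1$ of Proposition \ref{div}. This function vanishes at $\lambda$ to at least the same order as $a$. By Lemma \ref{count}, the profiles with $y^k<y$ thus account for the full multiplicity of $\lambda$. Hence $y^k\le-4\Re\lambda$ whenever $\lambda$ is an eigenvalue of $q^k$. The reverse inequality follows by using $G_2$.

\smallskip
\noindent$\bullet$ \textbf{Step III:} Proof of (2). Suppose that $u$ resolves along $t_n$. The $q^k$ and $x_n^k$ of Definition \ref{def} satisfy \eqref{profile}. Each function $y\mapsto\sqrt{t_n}\,q^k(t_ny-x_n^k)$ tends to $0$ in measure, so $\sqrt{\rho_{t_n}}\to W$ in measure. By Theorem \ref{amp}, $W=\sqrt w$. Thus the right side of \eqref{defect} vanishes, and $\nu_\sing=0$.
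\end{proof}

\section{Failure of soliton resolution for Schwartz data}\label{pfail}

\subsection{Proof of Theorem \ref{fail}}
We use the classical $N$-solitons with all norming constants equal to $1$, see \cite{ZS} or \cite[Part One, Chapter II, \S5]{FT}. Let $\lambda_1,\dots,\lambda_N\in\C_+$ be distinct, and let
\[
B_N(z)=\prod_{j=1}^N\frac{z-\lambda_j}{z-\bar\lambda_j}.
\]
There is $q_N\in\mathcal S(\R)$ with $a(\cdot\,;q_N)=B_N$ whose Jost functions have the following properties:
\begin{itemize}
\item they are rational in $z$, their only poles are at most simple poles at the $\bar\lambda_j$, and $f\to e_1$, $g\to e_2$ as $z\to\infty$;
\item $f(x;s)=B_N(s)\,g(x;s)^*$ for real $s$;
\item $f(0;\lambda_j)=g(0;\lambda_j)$ for every $j$.
\end{itemize}
At $x=0$, the first and third properties give $f-g=B_N(e_1-e_2)$. Since $\det(f-g,g)=B_N$, we get $g_1+g_2=f_1+f_2=1$. The second property then gives $g_2-g_1=B_N$. Thus
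\begin{equation}\label{sync}
f(0;\cdot)=\tfrac12(1+B_N,\,1-B_N),\qquad g(0;\cdot)=\tfrac12(1-B_N,\,1+B_N).
\end{equation}

\begin{lemma}\label{build}
Let $\tau=\beta\,ds+\tau_\sing$ be the Lebesgue decomposition of a nonzero finite positive measure with compact support, and let
\[
B(z)=\exp\Big(\frac1{2i}\int\frac{d\tau(s)}{z-s}\Big).
\]
There is $q\in L^2\cap C_b^\infty$ whose Jost functions satisfy
\begin{equation}\label{half}
f(0;\cdot)=\tfrac12h_-\,(1+B,\,1-B),\qquad g(0;\cdot)=\tfrac12h_+\,(1-B,\,1+B).
\end{equation}
Here $h_\pm$ are analytic, $1\le|h_\pm|\le\sqrt2$ in $\C_+$, and $|h_\pm|^2=2/(1+|B|^2)$ almost everywhere on $\R$. The potential $q$ has no eigenvalues, and
\begin{equation}\label{nuq}
d\nu_q=\frac2\pi\log\cosh\Big(\frac{\pi\beta}2\Big)\,ds+d\tau_\sing .
\end{equation}
\end{lemma}

\begin{proof}
Let $m=\tau(\R)$. For each $N$ choose distinct points $\xi_1,\dots,\xi_N$ in a fixed bounded interval, so that $\frac mN\sum\delta_{\xi_j}\rightharpoonup\tau$. Put $\lambda_j=\xi_j+im/4N$. Then $\|q_N\|_{L^2}^2=m$ and $B_N\to B$ in $\C_+$.

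We first bound the derivatives of $q_N$. Fix $L$ with $|\lambda_j|\le L-1$ for all $j$ and $N$. For $|z|\ge L$ we have $|B_N(z)|\le e^{m/2}$. In $\C_+$ we have $|f|\le1$, and in the lower half-plane $f(x;z)=B_N(z)g(x;\bar z)^*$. So $|f|\le e^{m/2}$ for $|z|\ge L$. Hence each coefficient of the expansion $f=e_1+\sum_{k\ge1}f^{(k)}(x)z^{-k}$ is bounded uniformly in $x$ and $N$. By \eqref{jost},
\[
\bar q_N=2if_2^{(1)},\qquad\partial_xf_1^{(k)}=q_Nf_2^{(k)},\qquad\partial_xf_2^{(k)}=2if_2^{(k+1)}-\bar q_Nf_1^{(k)} .
\]
By induction, $q_N$ is bounded in $C_b^\infty$. A subsequence converges locally uniformly to some $q\in L^2\cap C_b^\infty$.

Fix $z\in\C_+$, and let $f,g$ now denote the Jost functions of $q$. By \eqref{sync}, the right Jost functions of $q_N$ converge to a solution $\widetilde g$ of the equations for $g$ in \eqref{jost}, with $|\widetilde g|\le1$ and $\widetilde g(0)=\frac12(1-B,1+B)$. The Wronskian $e^{2izx}\det(\widetilde g,g)$ is constant and tends to $0$ as $x\to\infty$. So $g=h_+\widetilde g$, where $h_+=g_1(0)+g_2(0)$ is analytic and bounded by $\sqrt2$. Letting $x\to\infty$, we get $|h_+|\ge1$. The boundary values of $|h_+|$ are given by Lemma \ref{basic}(1). The same argument applies to $f$, and this proves \eqref{half}.

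It follows that $a(\cdot\,;q)=h_-h_+B$ has no zeros. The harmonic function $\log|h_-h_+|$ is bounded, so the singular part of $\nu_q$ is $\tau_\sing$. Almost everywhere on $\R$ we have $|B|=e^{-\pi\beta/2}$ and $|a|=2|B|/(1+|B|^2)$, which gives \eqref{nuq}.
\end{proof}

\begin{lemma}\label{decay}
In Lemma \ref{build}, assume that the boundary values of $B$ agree almost everywhere with a function in $C^\infty(\R)$ which omits the value $-1$. Then $q\in\mathcal S(\R)$.
\end{lemma}

\begin{proof}
Near infinity $B$ is analytic, tends to $1$ and has modulus $1$ on $\R$. So $\log|h_+|\in C_c^\infty(\R)$, and the boundary values of $h_+$ belong to $C_b^\infty$. The function $1+B$ has positive real part in $\C_+$, so it is outer, and its boundary values are bounded away from $0$. Hence $1/g_2(0;\cdot)$ is bounded in $\C_+$. Moreover
\[
r(s)=\frac{\overline{g_1(0;s)}}{g_2(0;s)}=\frac{\bar h_+}{h_+}\cdot\frac{1-\bar B}{1+B}
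\]
belongs to $L^2(\R)$, together with all its derivatives.

Let $x>0$, and let $T$ be the transfer matrix of \eqref{zs} from $0$ to $x$. The entire function $p=e^{izx}Te_1$ is the left Jost function of $q1_{(0,\infty)}$, so $|p|\le1$ in $\C_+$. For almost every real $s$ we have $|g(0;s)|=1$, and therefore $e_1=g_2(0)g(0)^*+\overline{g_1(0)}\,g(0)$. We apply $e^{isx}T$ and take the second component. This gives
\begin{equation}\label{marchenko}
\frac{p_2(s)}{g_2(0;s)}=-\overline{g_1(x;s)}+r(s)e^{2isx}g_2(x;s).
\end{equation}

We integrate \eqref{marchenko} against $k(s)=(s+i)^{-1}-(s+i\kappa)^{-1}$, where $\kappa>1$. The left side is bounded and analytic in $\C_+$, so it contributes $0$. By Cauchy's formula,
\[
2\pi\,|g_1(x;i)-g_1(x;i\kappa)|=\Big|\int r(s)\,e^{2isx}k(s)g_2(x;s)\,ds\Big| .
\]
The function $e^{2isx}kg_2$ has Fourier support in $[2x,\infty)$, and its $L^2$ norm is bounded independently of $x$ and $\kappa$. So the right side is at most $C\|\widehat r\,\|_{L^2(-\infty,-2x)}$. Letting $\kappa\to\infty$ and using Lemma \ref{basic}(2), we find that $g_1(x;i)=O(x^{-j})$ for every $j$.

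By \eqref{jost}, $\partial_x^2g_1(x;i)$ is bounded. By interpolation, $\partial_xg_1(x;i)$ also decays faster than every power. Since $qg_2=\partial_xg_1-2g_1$ at $z=i$, and $g_2\to1$, the same is true of $q$ as $x\to+\infty$.

The right Jost function of $\overline{q(-x)}$ is $(f_2(-x),f_1(-x))$. By \eqref{half} it has the same form at $x=0$ as $g$, with $h_-$ in place of $h_+$. So $q$ also decays rapidly as $x\to-\infty$. As $q\in C_b^\infty$, interpolation gives $q\in\mathcal S(\R)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{fail}]
Let $\sigma$ be the image of $\mu_0$ under $y\mapsto-y/4$.

(1) Write $\sigma=\omega\,ds+\sigma_\sing$, and define $\beta\ge0$ by $\cosh(\pi\beta/2)=e^{\pi\omega/2}$. Then $\beta$ has compact support and $\beta\le\omega+1$, so $\beta\in L^1$. Lemma \ref{build} with $\tau=\beta\,ds+\sigma_\sing$ gives a datum without eigenvalues and with $\nu=\sigma$. Thus $\mu=\mu_0$.

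(2) Let $E=\operatorname{supp}\sigma$ and $d(s)=\dist(s,E)$. The hypothesis implies that $E$ is a null set and that $\gamma<1$. Choose $L$ so large that $d(s)\ge1+\sigma(\R)$ for $|s|\ge L$. Let $\chi\in C^\infty(\R)$ be positive on $(-L,L)$ and zero elsewhere. Let $\widetilde d$ be a regularized distance to $E$: it is smooth off $E$, comparable to $d$, and $|\widetilde d^{(j)}|\le C_jd^{1-j}$. For small $\delta>0$ we put
\[
\beta=\delta\chi\widetilde d^{-\gamma}\in L^1(\R),\qquad\tau=\beta\,ds+\sigma .
\]

The boundary values of $B$ are smooth off $E$. To estimate them at a point $s$ near $E$, we split $\tau$ by a smooth cutoff to the interval of radius $d(s)/2$ around $s$. The $j$-th derivative of the Cauchy integral of the inner part is $O(d^{-\gamma-j})$, and that of the outer part is $O(d^{-1-j})$. Since $|B|=e^{-\pi\beta/2}$, we get
\[
|B^{(j)}(s)|\le C_j\,d(s)^{-2j}\exp\big(-c\,\delta\,d(s)^{-\gamma}\big).
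\]
Hence $B$, extended by $0$ on $E$, belongs to $C^\infty(\R)$. On $(-L,L)$ we have $|B|<1$. For $|s|\ge L$,
\[
\Big|\frac12\int\frac{d\tau(s')}{s-s'}\Big|\le\frac12+\frac12\int_{-L}^L\frac{\beta(s')}{L-|s'|}\,ds'<\pi
\]
if $\delta$ is small. So $B$ omits $-1$.

By Lemmas \ref{build} and \ref{decay}, there is $u_0\in\mathcal S(\R)$ without eigenvalues such that $\nu_\sing=\sigma$. Thus $\mu_\sing=\mu_0$. By \eqref{nuq}, $\int w\,dy\le\int\beta\,ds$, which is less than $\varepsilon$ for small $\delta$. By Theorem \ref{res}(2), the solution does not resolve along any sequence.
\end{proof}

\subsection{Further remarks}
\begin{enumerate}
\item If $u_0\in L^1\cap L^2$, then $a$ is continuous up to $\R$. If it has no real zeros, Lemma \ref{schur} gives $\nu_\sing=0$. If $e^{c|x|}u_0\in L^2$ for some $c>0$, then $a$ extends analytically across $\R$, and $\nu_\sing=0$ even when there are real zeros. So Theorem \ref{res}(1) applies to all exponentially decaying data. The data of Theorem \ref{fail}(2) have real zeros, and they do not contradict the conjecture in its generic form.

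\item The mass $\mu_0(\R)+\int w$ in Theorem \ref{fail}(2) can be arbitrarily small. Thus no smallness condition in $L^2$ implies soliton resolution.

\item Let $\mu_0$ be the Cantor measure in Theorem \ref{fail}(2). Then $\mu$ has no atoms, so $\sup_x\|u(t)\|_{L^2(x,x+1)}\to0$ by Theorem \ref{vel}. Since $u$ is bounded in $H^1$, we get $\|u(t)\|_{L^\infty}\to0$. On the other hand $\sqrt t\,\|u(t)\|_{L^\infty}\to\infty$, because $\mu$ is not absolutely continuous. The solution therefore disperses, but more slowly than radiation. It is the use of the $L^2$ norm in Definition \ref{def} that detects this part of the mass.

\item The proofs use the Lax pair throughout. We do not know whether singular continuous velocities occur for the non-integrable mass-subcritical powers on the line.
\end{enumerate}

\end{document}
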